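\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\cP}{\mathcal P}
\newcommand{\cD}{\mathcal D}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\spn}{\operatorname{span}}

\title{Catching all sound rays by stirring a gas, and exact controllability of the compressible Euler equations from any open set}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Can a force acting in a small fixed region steer a compressible inviscid gas exactly between two arbitrary states close to rest? The linearized equations suggest that it cannot, since vorticity does not move and sound rays may avoid the region. We prove that the answer is nevertheless positive for the barotropic Euler equations on $\T^d$, $d\ge2$. The result holds for every nonempty open control region, every genuinely nonlinear pressure law, and in $H^s$ for every integer $s>d/2+1$. In particular, the geometric control condition is not necessary for these equations. The force is first used to stir the gas slowly. Seen from the gas, the control region becomes a moving domain, and we show that a suitable stirring makes it catch all fluid particles and all sound rays.
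\end{abstract}

\tableofcontents

\section{Introduction and main results}

A gas at rest in a periodic box supports two kinds of small disturbances that stay away from a small fixed region: vortices, which do not move, and sound waves running along a closed geodesic that misses the region. A force acting only there seems unable to cancel them. However, the force can also set the gas in motion, and relative to a moving gas the region is no longer fixed. Letrouit \cite{Let} showed that a small ball, moving arbitrarily slowly along a suitable path, catches all geodesics of a flat torus. We use this idea to solve a nonlinear control problem in which the control region does not move.

Let $d\ge2$ and $\T^d=(\R/2\pi\Z)^d$. We consider the barotropic Euler equations
\begin{equation}\label{euler}
\partial_t\rho+\dv(\rho u)=0,\qquad
\partial_tu+u\cdot\nabla u+\frac{\nabla p(\rho)}{\rho}=f
\end{equation}
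near a rest state $(\bar\rho,0)$, $\bar\rho>0$. The pressure $p$ is smooth, $p'(\bar\rho)>0$, and $c=\sqrt{p'}$ is the speed of sound. We assume genuine nonlinearity at $\bar\rho$:
\begin{equation}\label{gnl}
\lambda:=1+\frac{\bar\rho\,c'(\bar\rho)}{c(\bar\rho)}\neq0 .
\end{equation}
For $p=\rho^\gamma$ with $\gamma\ge1$, one has $\lambda=(\gamma+1)/2$. The case $d=\gamma=2$ is the shallow water system. The problem is the following.

\begin{quote}
\textbf{(P):} Let $\omega\subset\T^d$ be a nonempty open set. Given two states close to $(\bar\rho,0)$ and of equal mass, is there a force $f$ supported in $\omega$ which drives the first one exactly to the second one?
\end{quote}

\paragraph{Role of the nonlinearity and of the time.}
For the linearization of \eqref{euler} at rest, the answer is negative in any time, for two independent reasons. First, $\operatorname{curl}u$ is constant in time outside $\omega$. Second, if some geodesic avoids $\overline\omega$, Gaussian beams \cite{Ral} prevent the exact control of the irrotational part. A positive answer must therefore come from the nonlinear terms. Small controls also need a long time, because the fluid particles have to be carried to $\omega$.

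\paragraph{Organization of the paper.}
Section \ref{s:main} answers (P). Section \ref{s:catch} states the geometric result on which the answer rests, and Section \ref{s:hist} discusses earlier work. The proofs are in Section \ref{s:proofs}, except for an extension lemma proved in the appendix.

\subsection{Main result}\label{s:main}

We write $\|\cdot\|_m$ for the norm of $H^m(\T^d)$.

\begin{theorem}\label{t:main}
Assume \eqref{gnl}. Let $\omega\subset\T^d$ be a nonempty open set, $s>d/2+1$ an integer, and $\varepsilon>0$. There exist $T,\delta>0$ with the following property. If
\[
\|(\rho_0-\bar\rho,u_0)\|_s\le\delta,\qquad \|(\rho_1-\bar\rho,u_1)\|_s\le\delta,\qquad \int\rho_0=\int\rho_1,
\]
then there are a force $f\in C([0,T];H^{s-1})$, compactly supported in $(0,T)\times\omega$, and a solution
$(\rho,u)\in C([0,T];H^s)\cap C^1([0,T];H^{s-1})$ of \eqref{euler} such that
\[
(\rho,u)(0)=(\rho_0,u_0),\qquad(\rho,u)(T)=(\rho_1,u_1).
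\]
Moreover $\|(\rho-\bar\rho,u)(t)\|_s+\|f(t)\|_{s-1}\le\varepsilon$ for all $t\in[0,T]$.
\end{theorem}

The condition on the mass is necessary. The solution is $C^1$, hence determined by $f$ and the initial state.

\begin{remark}
Taking a constant final state, we see that every small $H^s$ disturbance can be brought to rest before a shock forms. By waiting at rest and applying the theorem again, one obtains controllability in every time larger than $2T$.
\end{remark}

\begin{remark}
The result is local, and the proof uses both \eqref{gnl} and the flatness of the torus. We do not know what happens when $\lambda=0$, or on other manifolds. The negative example of \cite[Theorem 2]{Let} suggests that a slow stirring is not enough when the geodesic flow is chaotic.
\end{remark}

\subsection{Catching all rays by stirring}\label{s:catch}

We rescale time and velocity so that $c(\bar\rho)=1$. We set $r=\int_{\bar\rho}^\rho c(\rho')\,d\rho'/\rho'$ and regard $c$ as a function of $r$. Then $c(0)=1$ and $c'(0)=\lambda-1$. With $U=(r,u)$, system \eqref{euler} becomes $\cP(U)=(0,f)$, where
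\[
\cP(U)=\partial_tU+u\cdot\nabla U+c(r)\,\cD U,\qquad \cD(r,u)=(\dv u,\nabla r).
\]
The characteristic roots are $H_\iota=u\cdot\xi+\iota\,c|\xi|$ for $\iota\in\{-1,0,1\}$. The bicharacteristics of $H_0$ project to the \emph{particle paths} $\dot x=u$. Those of $H_{\pm1}$ project to the \emph{sound rays}. When $u$ is a gradient, the matrix $\nabla u$ is symmetric, and with $e=\pm\xi/|\xi|$ the sound rays solve
\begin{equation}\label{ray}
\dot x=u+ce,\qquad \dot e=-(I-e\otimes e)\big((\nabla u)e+\nabla c\big).
\end{equation}

We fix small concentric open balls $\omega_0\Subset\omega_1\Subset\dots\Subset\omega_4\Subset\omega$.

\begin{theorem}\label{t:catch}
Assume \eqref{gnl} and let $n\ge1$. For all small $\mu>0$ there is a smooth $U_\mu=(r_\mu,u_\mu)$ on $\R\times\T^d$ such that:
\begin{itemize}
\item[(i)] $u_\mu=\mu\nabla q(\mu t,x)$ and $r_\mu=\mu^2\tilde r(\mu t,x)$, where $q,\tilde r$ are bounded in $C^\infty$ uniformly in $\mu$ and vanish for $\mu t\notin(0,\frac12)$;
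\item[(ii)] $\cP(U_\mu)=F_\mu+R_\mu$, where both terms vanish for $\mu t\notin(0,\frac12)$, $F_\mu$ is supported in $\R\times\omega_0$, and $R_\mu=O(\mu^n)$ in every $C^k$;
\item[(iii)] every particle path and every sound ray of $U_\mu$ meets $\omega_1$ at some time in $[0,\frac1{2\mu}]$.
\end{itemize}
\end{theorem}

Here is the mechanism. A ray can avoid $\omega_1$ for a long time only if its direction is nearly resonant, and it then stays close to a subtorus. When the stirring speed increases fast enough, this subtorus is dragged along at $\lambda$ times the mean velocity of the gas on it. Of this factor, $1$ is due to transport and $\lambda-1$ to refraction by the pressure gradient. It remains to drag all subtori into $\omega_1$ with a single stirring.

\subsection{Earlier work}\label{s:hist}

The incompressible Euler equations are exactly controllable by theorems of Coron \cite{Cor96} and Glass \cite{Gl00}. There are no sound waves in that case. For a compressible inviscid gas, the exact results we know of are of two kinds.

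In dimension one, see Li and Rao \cite{LR} for classical solutions, Coron, Glass and Wang \cite{CGW} for a vanishing characteristic speed, and Glass \cite{Gl07} for entropy solutions. In higher dimension, the results of Zhou and Lei \cite{ZL} and Yao \cite{Yao} concern quasilinear wave equations, which is the type of equation satisfied by potential flows. They require geometric conditions under which the rays of the equilibrium reach the control region, as in the linear theory \cite{BLR}. Zhu's theorem on capillary water waves \cite{Zhu} also assumes this geometric control condition.

For the three-dimensional compressible Euler system, Nersisyan \cite{Ner} obtained approximate controllability by a finite-dimensional force, which is not localized. For a viscous gas, Ervedoza, Glass and Guerrero \cite{EGG} obtained local exact controllability near a \emph{nonzero} uniform current, with controls on the whole boundary. To our knowledge, (P) was open in every dimension $d\ge2$, even under the geometric control condition. Theorem \ref{t:main} settles it with no condition on $\omega$.

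Moving control regions were studied in \cite{LLTT}, and recently in \cite{HKT}. From \cite{Let} we take the scheme for catching every ray with a slow motion: run through widely separated time scales, so that each ray is caught at one of them, and use compactness to get a finite schedule. We also take the use of a waiting period much longer than everything that precedes it. In \cite{Let} the motion of the ball is prescribed and the rays are fixed. Here the motion has to be produced by the equation, and it bends the rays.

The other borrowed ideas are Coron's return method, potential flows and quasi-static deformations \cite{Cor96,Cor02}, the classification of directions by resonance lattices as in \cite{AM}, Russell's passage from a contraction to an exact control \cite{Rus}, and the removal of a fictitious control as in \cite{CL}.

\section{Proofs}\label{s:proofs}

\subsection{A stroke that catches all subtori}

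Let $\mathcal L$ be the set of primitive subgroups $\Lambda\subset\Z^d$, that is, those with $\Lambda=\Z^d\cap\spn\Lambda$. It is a closed subset of $\{0,1\}^{\Z^d}$, hence compact. For $\Lambda\in\mathcal L$, let $\Gamma_\Lambda$ be the connected subtorus $\{x:\ k\cdot x\in2\pi\Z\text{ for all }k\in\Lambda\}$. The mean of a function $g$ over $x+\Gamma_\Lambda$ is
\[
g^\Lambda(x)=\sum_{k\in\Lambda}\hat g_ke^{ik\cdot x}.
\]
If $g$ is smooth, then $\Lambda\mapsto g^\Lambda$ is continuous with values in $C^\infty$, and $\nabla g^\Lambda$ takes its values in $\spn\Lambda$. Fix a smooth $\vartheta\ge0$ which is positive exactly on $\omega_1$. Then $\vartheta^\Lambda$ is positive exactly on $\omega_1+\Gamma_\Lambda$.

A \emph{stroke} is a smooth real function $Q(\sigma,x)$ on $[0,1]\times\T^d$ which vanishes near $\sigma=0$ and $\sigma=1$, and such that $\Delta Q$ is supported in $[0,1]\times\omega_0$.

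\begin{lemma}\label{l:stroke}
There is a stroke $Q$ such that, for all $\Lambda\in\mathcal L$ and $\lambda'\in\{1,\lambda\}$, every solution of
\begin{equation}\label{avg}
y'(\sigma)=\lambda'\,\nabla Q^\Lambda(\sigma,y(\sigma))
\end{equation}
satisfies $\vartheta^\Lambda(y(\sigma))>0$ for some $\sigma\in(0,1)$.
\end{lemma}

\begin{proof}
Write $\Gamma=\Gamma_\Lambda$. We first claim that, if $x\notin\overline{\omega_0}+\Gamma$, the vectors $\nabla q^\Lambda(x)$ with $\operatorname{supp}\Delta q\subset\omega_0$ fill $\spn\Lambda$. Otherwise some nonzero $\xi\in\spn\Lambda$ is orthogonal to all of them. Taking $q=\Delta^{-1}g$ with $g\in C_c^\infty(\omega_0)$ of mean zero, we find that
\[
v(z)=\sum_{k\in\Lambda\setminus\{0\}}\frac{i\,\xi\cdot k}{|k|^2}\,e^{ik\cdot z}
\]
is constant on the open set $x-\omega_0\subset\T^d\setminus\Gamma$. Now $v$ is a derivative of the Green function of the flat torus $\T^d/\Gamma$. So it is integrable, and harmonic on $\T^d\setminus\Gamma$. The latter set is connected and has full measure. Hence $v$ is constant, which contradicts its Fourier expansion. This proves the claim.

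Next fix a triple $(\Lambda,\lambda',x)$. We look for a stroke which works for the solution starting at $x$. If $x\in\omega_1+\Gamma$, take $Q=0$. Otherwise there is a segment with direction in $\spn\Lambda$ from $x$ to a point of $\omega_1+\Gamma$. After shortening it, we may assume that it avoids $\overline{\omega_0}+\Gamma$, which is a compact subset of $\omega_1+\Gamma$. Parametrize it by a smooth $y(\sigma)$, constant near $\sigma=0,1$. By the claim and a partition of unity in $\sigma$, there is a stroke for which $y$ solves \eqref{avg}.

This stroke also works for all nearby triples. By compactness of $\mathcal L\times\{1,\lambda\}\times\T^d$, finitely many strokes $Q_1,\dots,Q_N$ suffice. The stroke $Q_j(\sigma)$ followed by $-Q_j(1-\sigma)$ returns every solution of \eqref{avg} to its starting point, whatever $\Lambda$ and $\lambda'$. Concatenate these $N$ round trips and reparametrize the result on $[0,1]$.
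\end{proof}

\subsection{Proof of Theorem \ref{t:catch}}

\paragraph{Step 1: construction.}
Repeat the stroke of Lemma \ref{l:stroke} on each interval $[j,j+1]$, $0\le j\le d$, and extend it by zero. We still call the result $Q$. For a parameter $\beta\ge2$, put
\[
\sigma(\tau)=-\frac1\beta\log(1-\beta\tau),\qquad q_0(\tau,x)=e^{\beta\sigma(\tau)}\,Q(\sigma(\tau),x)\qquad(0\le\tau<1/\beta),
\]
and $q_0=0$ for other $\tau$. This function is smooth and compactly supported in $0<\tau<\frac12$.

Let $h(r)=\int_0^rc$. To a function $q(\tau,x)$, with $\tau=\mu t$, associate $U=(r,u)$ by
\begin{equation}\label{bern}
u=\mu\nabla q,\qquad h(r)=-\mu^2\Big(\partial_\tau q+\tfrac12|\nabla q|^2\Big).
\end{equation}
The velocity component of $\cP(U)$ then vanishes. Its first component equals $\mu\,c(r)\big(\Delta q-\mu^2\mathcal N(q)\big)$, where
\[
\mathcal N(q)=c(r)^{-2}\,(\partial_\tau+\nabla q\cdot\nabla)\Big(\partial_\tau q+\tfrac12|\nabla q|^2\Big).
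\]
Fix $\varrho\in C_c^\infty(\omega_0)$ with integral $1$, and define
\[
q_{j+1}=q_0+\mu^2\Delta^{-1}\Big(\mathcal N(q_j)-\varrho\int_{\T^d}\mathcal N(q_j)\Big).
\]
The expression $\mathcal N(q)$ is a smooth function of $\mu^2$ and of the derivatives of $q$ of order at most two, and it vanishes when they do. By induction, the $q_j$ are supported in $0<\tau<\frac12$, and $q_{j+1}-q_j=O(\mu^{2j+2})$ in $C^\infty$. Moreover
\[
\Delta q_n-\mu^2\mathcal N(q_n)=\Big(\Delta q_0-\mu^2\varrho\int\mathcal N(q_n)\Big)+\Delta(q_n-q_{n+1}).
\]
So $q=q_n$ gives (i) and (ii), for any fixed $\beta$.

We use $\sigma\in[0,d+1]$ as time variable, and set
\[
a=\frac{d\sigma}{dt}=\mu e^{\beta\sigma},\qquad\text{so that}\qquad\dot a=\beta a^2 .
\]
The particle paths solve $dx/d\sigma=\nabla Q+O(\mu^2)$, for fixed $\beta$. Lemma \ref{l:stroke}, with $\Lambda=\Z^d$ and $\lambda'=1$, and the compactness of $\T^d$ show that they all meet $\omega_1$ when $\mu$ is small. It remains to choose $\beta$ so that the sound rays do too.

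\paragraph{Step 2: the equations of a ray.}
In Steps 2--4, the constants in $O(\cdot)$ are independent of $\beta$, $\mu$ and $k$. If $\mu$ is small enough in terms of $\beta$ and $n$, then $\beta^2a\le1$, and \eqref{bern} gives
\begin{gather*}
|u|+|\nabla u|=O(a),\qquad c-1=O(\beta a^2),\\
\partial_tu=\beta a^2\nabla Q+O(a^2),\qquad \nabla c=-(\lambda-1)\beta a^2\nabla Q+O(a^2).
\end{gather*}
Along a solution of \eqref{ray}, the terms $\pm(\nabla u)e$ cancel in the derivative of $e+u$:
\[
\frac{d}{dt}(e+u)=\partial_tu-\nabla c+(\nabla u)\big(u+(c-1)e\big)+\Big(e\cdot\big((\nabla u)e+\nabla c\big)\Big)e .
\]
On the right, the first two terms add up to $\lambda\beta a^2\nabla Q+O(a^2)$, the third is $O(a^2)$, and the last is $O(a)\,e$. For $k\in\Z^d$, let
\[
w_k=\frac{k\cdot(e+u)}{a}.
\]
We have $k\cdot e=O\big(a(|k|+|w_k|)\big)$. With primes denoting $d/d\sigma$, we obtain
\begin{align}
(k\cdot x)'&=w_k+O(|k|/\beta),\label{e1}\\
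w_k'&=\beta\big(\lambda\,k\cdot\nabla Q(\sigma,x)-w_k\big)+O(|k|+|w_k|).\label{e2}
\end{align}

\paragraph{Step 3: a stroke during which the resonances do not change.}
Suppose that no $\beta$ works. Then there is a sequence $\beta_i\to\infty$, with $\mu_i$ as small as required in Step 2, and there are sound rays $x_i(\sigma)$ which avoid $\omega_1$ on $[0,d+1]$.

Let $C_0=1+4|\lambda|\sup|\nabla Q|$ and $k\ne0$. For large $i$, \eqref{e2} gives
\begin{equation}\label{decay}
-\tfrac32\beta_i|w_k|\le|w_k|'\le-\tfrac12\beta_i|w_k|\qquad\text{whenever }|w_k|\ge C_0|k| .
\end{equation}
Let $\sigma_k^i$ be the first time at which $|w_k|\le C_0|k|$, or $d+1$ if there is none. By \eqref{decay},
\begin{equation}\label{dich}
|w_k(\sigma)|\le C_0|k|\ \text{ for }\sigma>\sigma_k^i,\qquad
|w_k(\sigma)|\ge e^{\beta_i(\sigma_k^i-\sigma)/2}\ \text{ for }\sigma<\sigma_k^i .
\end{equation}
After a diagonal extraction, $\sigma_k^i\to\sigma_k$ for every $k$. Thus $w_k(\sigma)$ stays bounded if $\sigma>\sigma_k$ and diverges if $\sigma<\sigma_k$. Since $w_k$ is linear in $k$, the sets
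\[
\{0\}\cup\{k:\sigma_k<\sigma\},\qquad0<\sigma<d+1,
\]
are primitive subgroups. They increase with $\sigma$, and each strict increase raises the rank. So the $\sigma_k$ take at most $d$ values in $(0,d+1)$, and one of the $d+1$ intervals $I=(j,j+1)$ contains none of them. Let $\Lambda$ be the corresponding subgroup.

\paragraph{Step 4: the limit.}
Let $k\notin\Lambda$. On compact subsets of $I$, we have $\beta_i/|w_k|\to0$ by \eqref{dich}, and $|w_k'|\le2\beta_i|w_k|$. By \eqref{e1} and one integration by parts, $e^{ik\cdot x_i}$ tends weakly to $0$ on $I$.

For $k\in\Lambda$, the functions $k\cdot x_i$ are uniformly Lipschitz on compact subsets of $I$. After a further extraction there is a curve $y$ in $\T^d$, locally Lipschitz on $I$ and with $y'\in\spn\Lambda$, such that $e^{ik\cdot x_i}\to e^{ik\cdot y}$ locally uniformly for all $k\in\Lambda$. Expanding in Fourier series, we get for every smooth $g$
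\begin{equation}\label{weak}
g(\sigma,x_i(\sigma))\rightharpoonup g^\Lambda(\sigma,y(\sigma))\quad\text{weakly on }I .
\end{equation}
For $k\in\Lambda$, divide \eqref{e2} by $\beta_i$. Since $w_k$ is locally bounded, $w_k-\lambda k\cdot\nabla Q(\sigma,x_i)$ tends to $0$ in the sense of distributions on $I$. With \eqref{e1} and \eqref{weak}, this gives $y'=\lambda\nabla Q^\Lambda(\sigma,y)$.

On the other hand $\vartheta(x_i)=0$, so \eqref{weak} gives $\vartheta^\Lambda(y)=0$ on $I$. This contradicts Lemma \ref{l:stroke}. \qed

\subsection{The linear problem: high frequencies}

From now on $n$ is fixed and $\mu$ is small. The notation $X\lesssim Y$ means that $X/Y$ is bounded independently of $\mu$ and of the objects $K,\overline W$ introduced below. The bound may depend on $n$. In contrast, the \emph{exponents} $C,C_1,C_2,N$ depend only on $d$ and $s$.

We stir twice and then wait. For a parameter $K\ge1$, set
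\[
U_*(t)=U_\mu(t)+U_\mu(t-1/\mu)=(r_*,u_*),\qquad T=2/\mu+K^2 .
\]
For $W=(w_r,w_u)$ and $\overline W=(\bar w_r,\bar w_u)$, define
\begin{gather*}
L_{\overline W}W=\partial_tW+(u_*+\bar w_u)\cdot\nabla W+c(r_*+\bar w_r)\cD W+B_{\overline W}W,\\
B_{\overline W}W=w_u\cdot\nabla U_*+w_r\Big(\int_0^1c'(r_*+\ell\bar w_r)\,d\ell\Big)\cD U_* .
\end{gather*}
Then $L_0$ is the linearization of $\cP$ at $U_*$, and
\begin{equation}\label{quasi}
\cP(U_*+W)=\cP(U_*)+L_WW .
\end{equation}

We assume that $\overline W\in C([0,T];H^{s-1})$ and $\sup_t\|\overline W\|_s\le\varepsilon_0\le1/T$. The system $L_{\overline W}W=F$ is symmetric hyperbolic. By \cite{Kato}, for data in $H^s$ and $F\in L^1H^s$ it has a unique solution in $C([0,T];H^s)$. In the $H^s$ energy estimate the growth rate is $\lesssim\mu\mathbf 1_{t\le2/\mu}+\varepsilon_0$, whose integral is $\lesssim1$. So the propagator satisfies
\begin{equation}\label{prop}
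\|S(t,t')\|_{H^s\to H^s}\lesssim1\qquad(t,t'\in[0,T]).
\end{equation}
The same bound holds for the propagator of $L_0$ on $H^{s+1}$. Finally,
\begin{equation}\label{pert}
M:=L_{\overline W}-L_0=\bar w_u\cdot\nabla+\gamma\,\cD+B',\qquad
\|\bar w_u\|_s+\|\gamma\|_s+\|B'\|_s\lesssim\varepsilon_0,
\end{equation}
where $\gamma$ is a scalar function and $B'$ a matrix function.

Fix $b\in C_c^\infty(\omega_2)$ with $0\le b\le1$ and $b=1$ near $\overline{\omega_1}$.

\begin{lemma}\label{l:theta}
There is a smooth family $\Theta(t)$, $0\le t\le1/\mu$, of real pseudodifferential operators of order $0$, equal to the identity near $t=0$ and to zero near $t=1/\mu$, such that
\[
[L_0,\Theta]=b\,\Theta_0+\Theta_{-1}
\]
and, uniformly in $t$,
\[
\|\Theta\|_{H^s\to H^s}+\|\Theta_0\|_{H^s\to H^s}+\|\Theta_{-1}\|_{H^s\to H^{s+1}}\lesssim\mu^{-C},\qquad
\|[M,\Theta]\|_{H^s\to H^s}\lesssim\varepsilon_0\mu^{-C}.
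\]
\end{lemma}

\begin{proof}
\emph{Scalar symbols.} Choose $t_0\in(0,1]$ such that any path of speed at most $2$ starting in $\omega_1$ stays in $\{b=1\}$ during a time $t_0$. Let $\Xi$ be smooth, equal to $1$ on $(-\infty,t_0/3]$ and to $0$ on $[t_0,\infty)$. For $\iota\in\{-1,0,1\}$, let $x_\iota(\cdot)$ be the projection of the bicharacteristic of $H_\iota$, for the state $U_*$, passing through $(x,\xi)$ at time $t$. Set
\[
J_\iota(t,x,\xi)=\int_0^tb(x_\iota(t'))\,dt',\qquad\theta_\iota=\Xi(J_\iota).
\]
These functions are homogeneous of degree $0$ in $\xi$, and $\theta_0$ does not depend on $\xi$. They equal $1$ near $t=0$. By Theorem \ref{t:catch}(iii), they vanish near $t=1/\mu$. Also,
\begin{equation}\label{transport}
\big(\partial_t+\partial_\xi H_\iota\cdot\partial_x-\partial_xH_\iota\cdot\partial_\xi\big)\theta_\iota=b\,\Xi'(J_\iota).
\end{equation}

We check that their derivatives of order $j$ on $|\xi|=1$ are $O(\mu^{-C(j)})$. In the time $\tau=\mu t\in[0,1]$, the particle paths solve an equation which is bounded in $C^\infty$, so this is clear for $\iota=0$. For sound rays, extend \eqref{ray} to $|e|\le2$ and replace $e$ by $\nu=e+(I-e\otimes e)u_*$. This change of variable is $O(\mu)$-close to the identity. Since $\nabla u_*$ is symmetric, the terms of size $\mu$ cancel in $\dot\nu$. With $z=\nu/\mu$, the equations take the form
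\[
\frac{dx}{d\tau}=z+X(\tau,x,\mu z),\qquad\frac{dz}{d\tau}=Y(\tau,x,\mu z),
\]
where $X,Y$ are bounded in $C^\infty$ uniformly in $\mu$. All $(x,z)$-derivatives of positive order of this vector field are bounded, and so are those of its flow for $\tau\in[0,1]$. Returning to $e$ and integrating in $t$ costs only powers of $\mu^{-1}$. Time derivatives are then estimated from \eqref{transport}.

\emph{The operator.} The spatial part of $L_0$ has symbol $i\mathsf H+B_0$, where $\mathsf H=\sum_\iota H_\iota\Pi_\iota(\xi)$ and the $\Pi_\iota$ are the spectral projectors of the symbol of $\cD$. They do not depend on $(t,x)$. Put $\theta=\sum\theta_\iota\Pi_\iota$ for $|\xi|\ge1$, and interpolate smoothly to $\theta_0I$ near $\xi=0$. We use the left quantization $\Op$ on $\T^d$.

Since $\theta$ commutes with $\mathsf H$, the operator $[L_0,\Op\theta]$ has order $0$ and principal symbol
\[
\mathsf e=\partial_t\theta+\partial_\xi\mathsf H\cdot\partial_x\theta-\partial_\xi\theta\cdot\partial_x\mathsf H+[B_0,\theta].
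\]
We have $\Pi_\iota(\partial_\xi\Pi_{\iota'})\Pi_\iota=0$ for all $\iota,\iota'$. Hence \eqref{transport} gives $\Pi_\iota\mathsf e\Pi_\iota=b\,\Xi'(J_\iota)\Pi_\iota$. The off-diagonal blocks of $\mathsf e$ are cancelled by adding to $\theta$ the symbol of order $-1$
\[
\sum_{\iota\ne\iota'}\frac{i\,\Pi_\iota\mathsf e\,\Pi_{\iota'}}{H_\iota-H_{\iota'}},
\]
cut off near $\xi=0$. It vanishes near $t=0$ and $t=1/\mu$. Let $\Theta$ be the real part of the resulting operator. The symbolic calculus gives the stated identity and the first bound, since only finitely many symbol seminorms are involved.

\emph{The commutator with $M$.} We use the following estimate \cite[Section 3.6]{Tay}: for $A\in\Op S^s_{1,0}$ with $s>0$,
\[
\|[A,g]w\|_0\le C_A\big(\|g\|_{\rm Lip}\|w\|_{s-1}+\|g\|_s\|w\|_{L^\infty}\big),
\]
where $C_A$ is bounded by a seminorm of the symbol of $A$. Write
\[
\langle D\rangle^s[g,\Theta]=[\langle D\rangle^s,g]\Theta-[\langle D\rangle^s\Theta,g].
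\]
Since $s>d/2+1$, this yields $\|[g,\Theta]w\|_s\lesssim\mu^{-C}\|g\|_s\|w\|_{s-1}$ for scalar $g$. Now
\[
[\gamma\cD,\Theta]=[\gamma,\Theta]\cD+\gamma[\cD,\Theta],
\]
and $[\cD,\Theta]$ has order $0$ because the principal symbols commute. The term $\bar w_u\cdot\nabla$ in \eqref{pert} is treated in the same way. The term $B'$ is bounded on $H^s$, which is an algebra.
\end{proof}

\subsection{The linear problem: vorticity and low frequencies}

The remainder $\Theta_{-1}$ is smoothing, but it is not small. We remove its effect during the second stirring and the waiting period.

\begin{lemma}\label{l:low}
Let $G\in L^\infty H^{s+1}$ be supported in $0\le t\le1/\mu$, and denote its norm by $|G|$. There is $F'$, depending linearly on $G$ and supported in $[0,T]\times\omega_2$, such that the solution of $L_0Z=F'-G$, $Z(0)=0$, satisfies
\[
\|F'\|_{L^\infty H^{s+1}}+\|Z\|_{L^\infty H^{s+1}}\lesssim K^C\mu^{-C}|G|,\qquad
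\|Z(T)\|_s\lesssim K^{-1}\mu^{-C}|G| .
\]
\end{lemma}

\begin{proof}
We take $F'=0$ on $[0,1/\mu]$. On this interval $\|Z\|_{s+1}\lesssim\mu^{-1}|G|$.

\emph{Second stirring.} Write $Z=(z_r,z_u)$ and $\mathcal T=\partial_t+u_*\cdot\nabla+(\nabla u_*)$. The velocity component of $L_0Z$ is $\mathcal Tz_u+\nabla(c(r_*)z_r)$. As $\nabla u_*$ is symmetric,
\[
\mathcal T\nabla\phi=\nabla(\partial_t\phi+u_*\cdot\nabla\phi)\quad\text{for every }\phi .
\]
On $[1/\mu,2/\mu]$, let $\alpha$ solve $\mathcal T\alpha=0$ with $\alpha(1/\mu)=z_u(1/\mu)$. Let $\tilde\theta(t)=\theta_0(t-1/\mu)$, and take
\[
F'=\big(0,(\partial_t\tilde\theta+u_*\cdot\nabla\tilde\theta)\,\alpha\big).
\]
By \eqref{transport}, this is supported in $\omega_2$. Both $F'$ and $Z$ are $\lesssim\mu^{-C}|G|$ in $H^{s+1}$. We have $\mathcal T(z_u-\tilde\theta\alpha)=-\nabla(c(r_*)z_r)$, with zero initial value. So $z_u-\tilde\theta\alpha=\nabla\phi$, where $\phi$ solves $\partial_t\phi+u_*\cdot\nabla\phi=-c(r_*)z_r$ with zero initial value. In particular $z_u(2/\mu)$ is the gradient of a periodic function.

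\emph{Waiting period.} Shift time so that this period is $[0,K^2]$. Here $U_*=0$. We take $F'=(g,0)$ with $g$ real, so that $z_u$ remains a gradient $\nabla\phi$. The function $w=z_r+i|D|\phi$ has the same Sobolev norms as $Z$, has a real mean, and solves
\[
\partial_tw+i|D|w=g .
\]
Let $\pi_j$ be the orthogonal projector on $E_j=\ker(\Delta+j)$. On $\T^d$, the Schr\"odinger equation is observable from every nonempty open set (see \cite{AM}). Applied to eigenfunctions, this gives $c_0>0$ such that
\[
\int b\,|\psi|^2\ge c_0\|\psi\|_0^2\qquad\text{for all $j$ and all }\psi\in E_j .
\]
So for each $j\le K^2$ there is a unique $\psi_j\in E_j$ with $\pi_j(b\psi_j)=-\pi_jw(0)$. It satisfies $\|\psi_j\|_0\lesssim\|w(0)\|_0$, and $\psi_0$ is real. Choose a real $\zeta\in C_c^\infty(0,1)$ with integral $1$, and set
\[
g=\frac{b(x)}{K^2}\,\zeta\Big(\frac t{K^2}\Big)\Big(\psi_0+\sum_{1\le j\le K^2}2\operatorname{Re}\big(e^{-it\sqrt j}\psi_j\big)\Big).
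\]
Then $g$ and $w$ are $\lesssim K^C\|w(0)\|_{s+1}$ in $H^{s+1}$.

In the formula
\[
e^{iK^2|D|}w(K^2)=w(0)+\int_0^{K^2}e^{it|D|}g\,dt,
\]
the resonant terms cancel $\sum_{j\le K^2}\pi_jw(0)$. In each other term, the Fourier mode $k$ of $b\psi_j$ or $b\overline{\psi_j}$ is multiplied by
\[
\int\zeta(\ell)\,e^{i\ell K^2(|k|\mp\sqrt j)}\,d\ell,\qquad\text{with }\ \big||k|\mp\sqrt j\big|\ge\frac1{3K}.
\]
The lower bound holds because $|k|^2$ and $j\le K^2$ are integers. These factors are $O(K^{-m})$ for every $m$, uniformly in $k$ and $j$. There are at most $K^2+1$ values of $j$, and $\|b\psi_j\|_s\lesssim K^s\|w(0)\|_0$. What is left of $w(0)$ has frequencies larger than $K$. Therefore $\|w(K^2)\|_s\lesssim K^{-1}\|w(0)\|_{s+1}$.
\end{proof}

\subsection{Exact controllability of the linear problem}

\begin{proposition}\label{p:lin}
There is an integer $N$, depending only on $d$ and $s$, with the following property. For small $\mu$, one can choose $K$ so that $T\le\mu^{-N}$ and so that the following holds with $\varepsilon_0=\mu^N$. For every $\overline W$ as above and every $z\in H^s$, there is $F$ supported in $[0,T]\times\omega_2$ such that
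\[
\int_0^TS(T,t)F(t)\,dt=z,\qquad\|F\|_{L^\infty H^s}\lesssim\mu^{-N}\|z\|_s .
\]
\end{proposition}

\begin{proof}
Let $v\in H^s$ and $W^0(t)=S(t,0)v$. Extend the operators of Lemma \ref{l:theta} by zero for $t\ge1/\mu$, and apply Lemma \ref{l:low} to $G=\Theta_{-1}W^0$. The function $W=\Theta W^0+Z$ satisfies $W(0)=v$ and
\[
L_{\overline W}W=\mathcal Cv+E,\qquad\text{where}\quad\mathcal Cv=b\,\Theta_0W^0+F',\quad E=[M,\Theta]W^0+MZ .
\]
The control $\mathcal Cv$ is linear in $v$ and supported in $\omega_2$. By \eqref{pert}, $\|MZ\|_s\lesssim\varepsilon_0\|Z\|_{s+1}$. The two lemmas and \eqref{prop} give
\[
\|W(T)\|_s\lesssim K^{-1}\mu^{-C_1}\|v\|_s,\qquad\|E\|_{L^1H^s}\lesssim\varepsilon_0K^{C_2}\mu^{-C_2}\|v\|_s,
\]
and $\|\mathcal Cv\|_{L^\infty H^s}\lesssim K^{C_2}\mu^{-C_2}\|v\|_s$. Take $K=\mu^{-C_1-1}$. Then take $N$ so large that $T\le\mu^{-N}$ and $K^{C_2}\mu^{-C_2}\le\mu^{1-N}$. Duhamel's formula now reads
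\[
\int_0^TS(T,t)\,(\mathcal Cv)(t)\,dt=-S(T,0)v+\mathcal Rv,\qquad\|\mathcal R\|_{H^s\to H^s}\lesssim\mu .
\]
By \eqref{prop} and a Neumann series, $\mathcal R-S(T,0)$ is invertible on $H^s$ for small $\mu$, and its inverse has norm $\lesssim1$. Take $F=\mathcal C\,(\mathcal R-S(T,0))^{-1}z$.
\end{proof}

\subsection{Proof of Theorem \ref{t:main}}

Since $N$ does not depend on $n$, we may take $n=3N+2$. Let $U^0,U^1$ be the two given states in the variables $(r,u)$. We choose $\delta$ so that $\|U^0\|_s,\|U^1\|_s\le\mu^{3N+1}$. By Theorem \ref{t:catch}(ii), $\cP(U_*)=F_*+R_*$, where $F_*$ is supported in $\omega_0$ and
\[
\|R_*\|_{L^1H^s}+\|R_*\|_{L^\infty H^s}\lesssim\mu^{3N+1}.
\]
The set
\[
\mathcal K=\big\{W:\ \|W\|_{L^\infty H^s}\le\mu^N,\ \|\partial_tW\|_{L^\infty H^{s-1}}\le1\big\}
\]
is convex, and compact in $C([0,T];H^{s-1})$ by Ascoli's theorem. For $\overline W\in\mathcal K$, let $\Phi(\overline W)$ be the set of $W\in\mathcal K$ such that $W(0)=U^0$, $W(T)=U^1$, and $F:=L_{\overline W}W+R_*$ is supported in $[0,T]\times\overline{\omega_2}$ with $\|F\|_{L^\infty H^s}\le1$.

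This set is not empty. Indeed, apply Proposition \ref{p:lin} to
\[
z=U^1-S(T,0)U^0+\int_0^TS(T,t)R_*(t)\,dt .
\]
We get $\|F\|_{L^\infty H^s}\lesssim\mu^{2N+1}$. Since $T\le\mu^{-N}$, \eqref{prop} gives $\|W\|_{L^\infty H^s}\lesssim\mu^{N+1}$, and the equation gives the same bound for $\partial_tW$ in $L^\infty H^{s-1}$. So $W\in\Phi(\overline W)$ if $\mu$ is small.

The sets $\Phi(\overline W)$ are convex. The graph of $\Phi$ is closed, because convergence of $\overline W$ and $W$ in $C([0,T];H^{s-1})$ implies convergence of $L_{\overline W}W$ in the sense of distributions. By the Kakutani--Fan--Glicksberg theorem, there is $W\in\Phi(W)$. It solves a linear problem with source in $L^\infty H^s$, so by uniqueness it belongs to $C([0,T];H^s)$.

By \eqref{quasi}, $U=U_*+W$ satisfies $\cP(U)=0$ outside $\overline{\omega_2}$. It joins $U^0$ to $U^1$, and $\sup_t\|U\|_s\lesssim\mu$. Inside $\omega_2$, it solves the equations with sources in both the mass and the momentum equations. Lemma \ref{l:glue} below replaces these by a force alone. Taking $\mu$ small in terms of $\varepsilon$ completes the proof. \qed

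\appendix
\section{From an exterior solution to a localized force}

Let $\Omega=\T^d\setminus\overline{\omega_2}$.

\begin{lemma}\label{l:glue}
Let $T\ge2$, and let $(\rho,u)\in C([0,T];H^s(\T^d))$ solve \eqref{euler} with $f=0$ in $(0,T)\times\Omega$. Assume that $\int\rho(0)=\int\rho(T)$ and that $\eta=\sup_t\|(\rho-\bar\rho,u)\|_s$ is small. Then there is a solution of \eqref{euler} on $\T^d$, in $C([0,T];H^s)\cap C^1([0,T];H^{s-1})$, with the same initial and final states, whose force $f\in C([0,T];H^{s-1})$ is compactly supported in $(0,T)\times\omega$. Its distance to $(\bar\rho,0)$ in $H^s$ and the norm of $f$ in $H^{s-1}$ are $O(\eta)$, uniformly in $t$ and $T$.
\end{lemma}

\begin{proof}
We use the variables $Y=(\rho-\bar\rho,m)$, with $m=\rho u$. Note that $s\ge3$. By the equations,
\[
\partial_t^jY\in C([0,T];H^{s-j}(\Omega))\qquad\text{for }j\le2,
\]
with norms $O(\eta)$. Extend $Y|_\Omega$ to $\T^d$ by a fixed linear extension operator which is bounded on $H^j$ for all $0\le j\le s$. The extension $Y^e$ has the same regularity on $\T^d$.

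Let $Y^0$ and $Y^1$ be the unforced solutions on $\T^d$ with data $Y(0)$ at time $0$ and $Y(T)$ at time $T$. For small $\eta$ they exist for a unit time \cite{Kato}, with the same regularity and bounds. By finite speed of propagation, they coincide with $Y$ outside $\omega_3$ on $[0,t_1]$ and on $[T-t_1,T]$ respectively, where $t_1\in(0,1)$ depends only on the balls. Take smooth cutoffs $\chi_0(t),\chi_1(t)$ supported in these two intervals, equal to $1$ near $0$ and near $T$ respectively. Then
\[
(\rho^\sharp-\bar\rho,m^\sharp)=\chi_0Y^0+\chi_1Y^1+(1-\chi_0-\chi_1)Y^e
\]
equals $Y$ outside $\omega_3$, and is an unforced solution near $t=0$ and near $t=T$.

Put
\[
\tilde\rho=\rho^\sharp-\varrho\int\big(\rho^\sharp-\rho(0)\big)\,dx,\qquad g=\partial_t\tilde\rho+\dv m^\sharp .
\]
By the equality of the masses, $\tilde\rho=\rho^\sharp$ near $t=0$ and $t=T$. The function $g$ belongs to $C(H^{s-1})\cap C^1(H^{s-2})$. It has mean zero in $x$, is supported in $\overline{\omega_3}$, and vanishes near $t=0$ and $t=T$.

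Bogovskii's operator $\mathcal B$ on the ball $\omega_4$ is a right inverse of the divergence. It maps the mean-zero functions of $H_0^j(\omega_4)$ boundedly into $H_0^{j+1}(\omega_4)$, for every $j\ge0$ \cite[Section III.3]{Gal}. So $\tilde m=m^\sharp-\mathcal Bg$ belongs to $C(H^s)\cap C^1(H^{s-1})$, and $\partial_t\tilde\rho+\dv\tilde m=0$.

Set $\tilde u=\tilde m/\tilde\rho$, and define $f$ by the second equation of \eqref{euler} for $(\tilde\rho,\tilde u)$. It vanishes outside $\overline{\omega_4}$ and near $t=0$ and $t=T$. All the terms above are $O(\eta)$ in the required norms.
\end{proof}

\end{document}
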